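\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\newtheorem{fact}[equation]{Fact}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\spsp}{\Sigma^{[k]}\Pi\Sigma\Pi}
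\DeclareMathOperator{\rank}{rank}

\title{Polynomial time deterministic identity testing for $\spsp$ circuits with few high degree monomials per factor via Khovanskii's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic black-box identity test, in characteristic zero, for a class of $\spsp$ circuits of unbounded bottom fan-in. Let $k$ and $\delta$ be constants. If every factor in a circuit of size $s$ has at most $t$ monomials of degree larger than $\delta$, then the test runs in time $2^{O(t^2)}s^{O(1)}$, which is polynomial for $t=O(\sqrt{\log s})$. Already the case $t=0$ extends the algorithm of Peleg and Shpilka for $\Sigma^{[3]}\Pi\Sigma\Pi^{[2]}$ circuits to all constant top and bottom fan-ins. In place of rank bounds, which fail in our model, the proof uses valuations and Khovanskii's fewnomial theorem.
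\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In polynomial identity testing (PIT) we must decide whether a given arithmetic circuit computes the zero polynomial. A black-box algorithm may only evaluate the circuit. A deterministic black-box algorithm for a class of circuits therefore amounts to an explicit \emph{hitting set}, a set of points that contains a nonzero of every nonzero polynomial in the class. Small hitting sets exist, but they have been constructed only for restricted classes.

Depth-$4$ circuits have a special place among these classes. By the depth reduction of Agrawal and Vinay \cite{AV08}, explicit polynomial size hitting sets for them would give quasi-polynomial ones for general circuits of polynomial degree. Much of the work on depth $4$ concerns bounded top fan-in. A $\spsp$ circuit computes a polynomial of the form
\begin{equation}\label{eq:model}
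F=\sum_{i=1}^{k}T_i,\qquad T_i=\prod_j f_{i,j},
\end{equation}
where each \emph{factor} $f_{i,j}$ is given as a sum of monomials. If all the factors have degree at most $\delta$ then it is a $\spsp^{[\delta]}$ circuit. The size of a circuit is its number of wires, so the size bounds the degree.

Peleg and Shpilka \cite{PS21} obtained a polynomial time test for $k=3$ and $\delta=2$, and asked about larger values of both parameters. In this paper we handle all constants $k$ and $\delta$, and we also allow every factor to contain a growing number of monomials of arbitrary degree. The exponent of the running time does not depend on that number.

\paragraph{Known results:}
For depth-$3$ circuits of constant top fan-in, the approach of Dvir and Shpilka \cite{DS07} led to polynomial size hitting sets \cite{KS09,SS12}. Agrawal et al.\ \cite{ASSS16} extended this to any polynomial in products of linear forms, provided that the products have constant transcendence degree.

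For depth $4$, Garg, Oliveira and Sengupta \cite{GOS25} extended \cite{PS21} to $k=3$ and any constant $\delta$. Guo and Wang \cite{GW25} independently treated that case when one summand is squarefree. Garg et al.\ \cite{GOSSS26} handled $\delta=2$ and any constant $k$. For general constants $k$ and $\delta$, Dutta, Dwivedi and Saxena \cite{DDS21} gave quasi-polynomial hitting sets. A recent account of these works appears in \cite{KST26}.

Results that allow factors of unbounded degree need other restrictions. Examples are multilinearity \cite{SV18}, a bound on the transcendence degree of all the factors together \cite{BMS13}, a bound on the number of distinct factors \cite{GKPS11,KPT15}, or that the factors are sums of univariates \cite{DDS21}. Our circuits need not satisfy any of these. The best earlier bound for them that we are aware of is the subexponential one for all constant depth circuits \cite{LST21}.

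\paragraph{Fewnomials and PIT:}
The algorithms of \cite{PS21,GOS25} follow the program of \cite{BMS13,Gup14}. A Sylvester-Gallai type theorem shows that the factors of a simple and minimal identity have bounded transcendence degree, and this permits a reduction to few variables. No such bound holds once the degree is unrestricted, even for binomials. The identity
\[
x_1\cdots x_d\;-\;x_{d+1}\cdots x_{2d}\;-\;(x_1\cdots x_d-x_{d+1}\cdots x_{2d})=0
\]
has three summands, and its factors have transcendence degree $2d$.

To see what can be used instead, consider the question of whether two products are equal. Keep one variable $y$ free and substitute a point for the others. The main danger is that two coprime factors $f$ and $g$ acquire a common root, so the point should be a nonzero of their resultant. If $f$ and $g$ have $t$ monomials and degree $d$, then the obvious bound on the number of monomials of the resultant is $d^{O(t)}$. This is polynomial only for constant $t$.

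It is better not to eliminate $y$. Let the point move along the curve $(2^\sigma,3^\sigma,5^\sigma,\ldots)$, with $\sigma$ real, and count the solutions $(\sigma,y)$ of $f=g=0$. Khovanskii's theory of fewnomials \cite{Kho91} bounds the number of nondegenerate solutions by $2^{O(t^2)}$ as long as $y$ stays in a sector of angle about $1/d$. Since $O(d)$ sectors cover the plane, one expects at most $2^{O(t^2)}d$ bad values of $\sigma$. Our proof makes this count rigorous, including the degenerate solutions, and finds a replacement for coprimality that works for any number of products.

\subsection{Our results}

All fields have characteristic zero. We call a set \emph{explicit} if it can be listed in deterministic time polynomial in the stated bound on its size.

\begin{definition}\label{def:factor}
A \emph{$(\delta,t,e,d)$-factor} is a nonzero polynomial of degree at most $d$ of the form
\[
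f=q+h(\mu_1,\ldots,\mu_t),
\]
where $\deg q\le\delta$, $\deg h\le e$, and $\mu_1,\ldots,\mu_t$ are monomials of degree at most $d$.
\end{definition}

Different factors may use different $q$, $h$ and $\mu_i$. A nonzero polynomial of degree at most $d$ with at most $t$ monomials of degree larger than $\delta$ is a $(\delta,t,1,d)$-factor.

\begin{theorem}\label{thm:main}
Fix $k\ge1$ and $\delta\ge0$. For all $n,d\ge2$ and $t,e\ge1$ there is an explicit set $\cH\subset\ZZ^n$ of size
\[
2^{O(t^2)}\cdot e^{O(t)}\cdot(nd)^{O(1)}
\]
with the following property. Let $T_1,\ldots,T_\ell$ be products of $n$-variate $(\delta,t,e,d)$-factors, and assume that $\{T_1,\ldots,T_\ell\}$ has transcendence degree at most $k$. If $F$ is a nonzero polynomial of degree at most $d$ that can be written as a polynomial in $T_1,\ldots,T_\ell$, then $F$ is nonzero at some point of $\cH$. The implied constants depend only on $k$ and $\delta$.
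\end{theorem}

Any $k$ polynomials have transcendence degree at most $k$, so the theorem applies to \eqref{eq:model}.

\begin{corollary}[PIT for $\spsp$ circuits with few high degree monomials]\label{cor:main}
Fix $k$ and $\delta$. The $\spsp$ circuits of size $s$ in which every factor has at most $t$ monomials of degree larger than $\delta$ have an explicit hitting set of size $2^{O(t^2)}s^{O(1)}$. In particular, they can be tested in deterministic polynomial time when $t=O(\sqrt{\log s})$.
\end{corollary}

\begin{remark}
The bound $t$ is per factor. The whole circuit may contain polynomially many high degree monomials, and each may involve all the variables. Theorem~\ref{thm:main} also stays polynomial for $t=\sqrt{\log s}$ and $e=2^{\sqrt{\log s}}$, where a single factor can have $s^{\Omega(1)}$ monomials of unbounded degree.
\end{remark}

\begin{remark}\label{rem:k}
If every factor has at most $t$ monomials in total, then the proof gives size $(2^{t^2}knd)^{O(k^2)}$, with an absolute constant in the exponent.
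\end{remark}

\subsection{Proof outline}

As in \cite{BMS13,ASSS16}, we look for a substitution that keeps a transcendence basis $T_1,\ldots,T_r$ algebraically independent. We leave $r\le k$ variables free and assign a point $a$ to the rest.

The first step is a criterion that looks at only $r+1$ factors at a time. Such a tuple satisfies an algebraic relation in the $r$ free variables. Roughly, we show that the $T_i$ remain independent if none of these relations loses a vertex of its Newton polytope at $a$. Behind this is an idea of Bieri and Groves \cite{BG84}, who studied the values that valuations take on an $r$-dimensional variety by projecting to $r+1$ dimensions. We then observe that losing a vertex forces a certain system of $r+1$ equations to lose a solution. Points at which no solution is lost are called \emph{regular}. This step makes no assumption on the form of the factors.

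The second step finds a regular point for each fixed system. We construct a short list of curves, each given by $O(t)$ exponential functions of a real parameter, such that one of the curves contains a regular point. Near a point of that curve which is not regular, some solution escapes to infinity or degenerates. Each such event yields a nondegenerate solution of a single real system, and Khovanskii's theorem bounds their number.

Finally, regularity is an open condition. A polynomial curve through all our candidate points therefore contains a point that is regular for all the systems at once.

Several ingredients have precedents. Evaluation at powers of primes comes from sparse interpolation \cite{BT88}. Real root bounds for sums of products of sparse polynomials were connected to PIT and lower bounds by Koiran \cite{Koi11}, see also \cite{GKPS11,KPT15}. A zero estimate along a transcendental curve also underlies the recent hitting sets for sums of powers of linear forms \cite{BLMSSS26}.

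\subsection{Conclusions and future research}

We do not settle PIT for general $\spsp$ circuits, where $t$ can be as large as the size. We also prove no rank bound, so the conjectures of \cite{BMS13,Gup14} are bypassed and not resolved.

The first step of the proof holds for arbitrary factors. A positive answer to the following question would thus give polynomial size hitting sets for all $\spsp$ circuits with constant $k$.

\begin{problem}
Fix $k$, and consider a system \eqref{eq:system} whose factors have $t$ monomials and degree $d$. Is the number of integers $\sigma\ge0$ for which $(2^\sigma,3^\sigma,5^\sigma,\ldots)$ is not regular for the system bounded by a polynomial in $t$ and $d$?
\end{problem}

The recent disproof of the real $\tau$-conjecture \cite{Tau26} is a reason for caution here. Positive characteristic is also open, since our count of solutions takes place over the reals.

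\subsection{Organization}

Section~\ref{sec:prelim} collects notation and standard tools. Section~\ref{sec:khov} states Khovanskii's theorem and the version for families that we need, whose proof is deferred to Section~\ref{sec:missing}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, with one subsection for each of the three steps above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The coefficients of finitely many polynomials generate a field that embeds in $\CC$, and our hitting sets consist of integer points. We may therefore work over $\CC$. We write $[n]=\{1,\ldots,n\}$, and $\pi_1,\pi_2,\ldots$ for the primes. For vectors $z$ and $\alpha$ we write $z^\alpha=\prod_jz_j^{\alpha_j}$. The \emph{support} of $A=\sum_\alpha A_\alpha z^\alpha$ is $\{\alpha: A_\alpha\ne0\}$. A \emph{vertex} of $A$ is a vertex of the convex hull of its support. For a vector $c$, an integer vector $u$ and a scalar $\xi$ we write $c\xi^u=(c_j\xi^{u_j})_j$. The words open, closed and dense refer to the Zariski topology unless we say otherwise.

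\subsection{Facts from algebra}

\subsubsection{Annihilating polynomials}

\begin{claim}\label{cla:ann}
Let $g=(g_0,\ldots,g_r)$ be nonzero polynomials in $K[y_1,\ldots,y_r]$, of degree at most $d$ and of transcendence degree $r$ over $K$. The ideal of their relations is generated by one polynomial $A\in K[z_0,\ldots,z_r]$, called their \emph{annihilator}, and $\deg A\le(r+1)d^r$. For every algebraically closed $\Omega\supseteq K$, the hypersurface $\{A=0\}\subset\Omega^{r+1}$ is irreducible and $g((\Omega^*)^r)$ is dense in it.
\end{claim}

\begin{proof}
The ideal is prime of height one, hence principal. Kernels of linear maps commute with field extension, so $A$ also generates the prime ideal of relations over $\Omega$. This gives the last sentence. For $D=(r+1)d^r$ we have
\[
\binom{D+r+1}{r+1}>d^r\binom{D+r}{r}\ge\binom{dD+r}{r}.
\]
Hence the monomials of degree at most $D$ in $g$ are linearly dependent, and $A$ divides the resulting relation.
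\end{proof}

\begin{claim}\label{cla:expose}
Let $\alpha$ be a vertex of a polynomial in $r+1$ variables of degree at most $D$, where $D\ge1$. There is $u\in\ZZ^{r+1}$ with $\|u\|_\infty\le(r+1)!\,D^{r+1}$ such that $\ip{u,\alpha}>\ip{u,\beta}$ for every other $\beta$ in the support.
\end{claim}

\begin{proof}
The inequalities $\ip{u,\alpha-\beta}\ge1$ are feasible, and their coefficients are integers of absolute value at most $D$. Take a basic solution, write it using Cramer's rule, and multiply by the absolute value of the denominator.
\end{proof}

\subsubsection{Valuations}

A valuation on a field $K$ is a homomorphism $v$ from $K^*$ to an ordered abelian group that satisfies $v(a+b)\ge\min(v(a),v(b))$, where $v(0)=\infty$. A sum with a unique term of least value is nonzero. We order $\QQ\times\QQ^r$ lexicographically. The following facts are standard, see \cite{EP05}.

\begin{fact}\label{fact:val}
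Let $v$ be an integer valued valuation on $K$, and let $T_1,\ldots,T_r$ be algebraically independent over $K$. The formula
\[
\hat v\Big(\sum_\gamma b_\gamma T^\gamma\Big)=\min_{\gamma:\,b_\gamma\ne0}\,(v(b_\gamma),\gamma)
\]
defines a valuation on $K(T_1,\ldots,T_r)$. It extends to every finite extension of this field, with values in $\QQ\times\QQ^r$. The first coordinate of such an extension is again a valuation.
\end{fact}

\subsubsection{Nondegenerate solutions}

Consider $r+1$ Laurent polynomials in $r+1$ variables. By a \emph{solution} we always mean a common zero all of whose coordinates are nonzero. A solution is \emph{nondegenerate} if the Jacobian determinant does not vanish at it.

\begin{claim}\label{cla:open}
Fix finite sets containing the supports of the polynomials, and let the coefficients vary over $\CC$. The number of nondegenerate solutions is bounded. For every $\nu$, the coefficient vectors for which this number is at least $\nu$ form an open set.
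\end{claim}

\begin{proof}
Boundedness follows from B\'ezout's theorem. The set in question is constructible by Chevalley's theorem, and it is open in the Euclidean topology by the implicit function theorem. A constructible set that is open in the Euclidean topology is Zariski open.
\end{proof}

\subsection{Two explicit constructions}

Distinct monomials take distinct values at $(\pi_1,\ldots,\pi_n)$, so a Vandermonde determinant gives the following.

\begin{fact}[\cite{BT88}]\label{fact:primes}
A nonzero $n$-variate polynomial with at most $N$ monomials is nonzero at $(\pi_1^i,\ldots,\pi_n^i)$ for some $0\le i<N$. In particular, these points for $i=0,1,2,\ldots$ are dense in $\CC^n$.
\end{fact}

\begin{claim}\label{cla:bias}
For all $n,m\ge1$ there is an explicit set $\cW_{n,m}$ of $O((nm2^m)^2)$ matrices in $\{0,1\}^{n\times m}$ with the following property. For every integer matrix $\Lambda$ with $n$ columns and rank less than $m$, some $W\in\cW_{n,m}$ satisfies $\rank(\Lambda W)=\rank\Lambda$.
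\end{claim}

\begin{proof}
Take a $2^{-m}$-biased multiset in $\{0,1\}^{nm}$, that is, one on which every nontrivial character of $\mathbb{F}_2^{nm}$ has mean at most $2^{-m}$ in absolute value. Explicit ones of the stated size are given in \cite{AGHP92}.

Let $\rho=\rank\Lambda$. We may replace the rows of $\Lambda$ by a basis of the lattice of all integer vectors in their rational span. Such a basis is linearly independent modulo $2$. For every nonzero $b\in\mathbb{F}_2^n$, expansion in characters gives $\Pr_W[bW\equiv0 \pmod 2]\le2^{-m}+2^{-m}$. The row space modulo $2$ has fewer than $2^{m-1}$ nonzero vectors. Hence for some $W$ the matrix $\Lambda W$ has rank $\rho$ modulo $2$, and so also over $\QQ$.
\end{proof}

\section{Khovanskii's theorem and a variant for families}\label{sec:khov}

We use Khovanskii's bound for trigonometric quasi-polynomials, with the constants rounded up.

\begin{theorem}[Khovanskii, {\cite[\S1.4]{Kho91}}]\label{thm:khov}
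Let $\lambda_1,\ldots,\lambda_L$ and $\varphi_1,\ldots,\varphi_L$ be real linear forms on $\RR^m$. Let $P_1,\ldots,P_m$ be real polynomials of degree at most $\beta$, where $\beta\ge1$, in the functions $\exp\lambda_j$, $\cos\varphi_j$ and $\sin\varphi_j$. In the region where $|\varphi_j|<\pi/2$ for all $j$, the number of common zeros of $P_1,\ldots,P_m$ at which the Jacobian determinant is nonzero is at most
\[
2^{5L^2}(4m\beta)^{m+3L}.
\]
\end{theorem}

The bound does not depend on the coefficients of the linear forms. We need a version that counts the times at which a moving complex system has fewer solutions than usual.

\begin{definition}
Let $\sigma$ be a real parameter and let $\zeta=(\zeta_0,\ldots,\zeta_r)$ be complex variables. A \emph{term} is a function $\exp(\lambda\sigma)\,\zeta^b$ with $\lambda\in\RR$ and $b\in\ZZ^{r+1}$.
\end{definition}

\begin{theorem}\label{thm:family}
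Let $R_0,\ldots,R_r$ and $E$ be positive integers. Consider a set of at most $L$ terms that contains $\zeta_i$ and $\zeta_i^{-1}$ for all $i$, and in which every term satisfies $\sum_i|b_i|/R_i\le1$. Let $G_0,\ldots,G_r$ be complex polynomials of degree at most $E$ in these terms. Let $N(\sigma)$ be the number of nondegenerate solutions $\zeta$ of $G_0(\sigma,\zeta)=\cdots=G_r(\sigma,\zeta)=0$, and let $\nu=\max_{\sigma\in\RR} N(\sigma)$. Then the number of real $\sigma$ with $N(\sigma)<\nu$ is at most
\[
2^{5L^2}(64L^2E)^{5L}\,R_0R_1\cdots R_r .
\]
\end{theorem}

What matters for us is that the $R_i$, which bound the degrees, are not raised to a power depending on $L$. The proof appears in Section~\ref{sec:missing}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $F$ and $T_1,\ldots,T_\ell$ be as in the theorem, in the variables $x=(x_1,\ldots,x_n)$. Order the products so that $T_1,\ldots,T_r$ is a transcendence basis of $\{T_1,\ldots,T_\ell\}$. If $r=0$ then $F$ is a nonzero constant, so assume $1\le r\le k$.

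Complete $T_1,\ldots,T_r$ to a transcendence basis of $\CC(x)$ by a set $x'$ of $n-r$ variables. Call the remaining variables $y=(y_1,\ldots,y_r)$, and put $K=\CC(x')$. Then $T_1,\ldots,T_r$ are algebraically independent over $K$, and $K(y)$ is a finite extension of $K(T_1,\ldots,T_r)$. For $a\in\CC^n$ and $f\in\CC[x]$, let $f(a,y)\in\CC[y]$ be the result of replacing each variable of $x'$ by the corresponding coordinate of $a$. The other coordinates of $a$ are ignored.

Let $\cG$ consist of $y_1,\ldots,y_r$ and all the factors of $T_1,\ldots,T_r$. Every member of $\cG$ is a $(\delta,t,e,d)$-factor. Set
\[
D=(k+1)d^k,\qquad U=(k+1)!\,D^{k+1}.
\]
A \emph{test} is a pair $(g,u)$, where $g\in\cG^{r+1}$ has transcendence degree $r$ over $K$, and $u\in\ZZ^{r+1}$ satisfies $\|u\|_\infty\le U$. For $a\in\CC^n$ and $c\in(\CC^*)^{r+1}$, let $N_{g,u}(a,c)$ be the number of nondegenerate solutions $(\xi,y)$ of
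\begin{equation}\label{eq:system}
g_j(a,y)=c_j\,\xi^{u_j},\qquad j=0,\ldots,r.
\end{equation}
Let $\nu_{g,u}$ be the maximum of $N_{g,u}(a,c)$ over all $a$ and $c$.

\begin{definition}\label{def:regular}
A point $a\in\CC^n$ is \emph{regular} for the test $(g,u)$ if $N_{g,u}(a,c)=\nu_{g,u}$ for some $c$.
\end{definition}

By Claim~\ref{cla:open}, the points that are regular for a given test form a nonempty open set.

\subsection{Regular points preserve algebraic independence}\label{sec:criterion}

The next proposition uses nothing about the factors except the bound on their degree.

\begin{proposition}\label{prop:criterion}
If $a$ is regular for every test, then $T_1(a,y),\ldots,T_r(a,y)$ are algebraically independent over $\CC$.
\end{proposition}

Fix such a point $a$. Choose power series $\omega_l\in\CC[[\varepsilon]]$ that are algebraically independent over $\CC(\varepsilon)$. Embed $K$ in $\CC((\varepsilon))$ by sending each variable $x_l$ of $x'$ to $a_l+\varepsilon\omega_l$. Let $\Omega$ be the algebraic closure of $\CC((\varepsilon))$, the field of Puiseux series, and let $v$ be the order in $\varepsilon$. Thus $v$ vanishes on $\CC^*$, and $v(x_l-a_l)>0$ for every $x_l$ in $x'$.

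\begin{lemma}\label{lem:vertex}
Let $g\in\cG^{r+1}$ have transcendence degree $r$ over $K$. Scale its annihilator $A$ so that $\min_\beta v(A_\beta)=0$. Then $v(A_\alpha)=0$ for every vertex $\alpha$ of $A$.
\end{lemma}

\begin{proof}
Suppose that $v(A_\alpha)>0$. By Claims~\ref{cla:ann} and~\ref{cla:expose} there is a test $(g,u)$ such that $\alpha$ is the unique maximizer of $\ip{u,\cdot}$ on the support of $A$. Write $\nu=\nu_{g,u}$. We shall find $c\in(\CC^*)^{r+1}$ for which the system
\begin{equation}\label{eq:generic}
g_j(x',y)=c_j\,\xi^{u_j},\qquad j=0,\ldots,r,
\end{equation}
has $\nu+1$ nondegenerate solutions over $\Omega$. This is a contradiction. Indeed, the existence of parameters for which \eqref{eq:system} has $\nu+1$ distinct nondegenerate solutions is expressed by polynomial equations and inequations with complex coefficients. They cannot be satisfied over $\CC$, and so by the Nullstellensatz they cannot be satisfied over $\Omega$.

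Let $\bar A\in\CC[z]$ be the reduction of $A$ modulo $\varepsilon$, which is nonzero. We impose four conditions on $c$.
\begin{enumerate}
\item $N_{g,u}(a,c)=\nu$.
\item $\bar A(c)\ne0$.
\item Every solution of \eqref{eq:generic} over $\Omega$ is nondegenerate.
\item For every $\xi\in\Omega^*$ with $A(c\xi^u)=0$ there is $y$ such that $(\xi,y)$ is a solution of \eqref{eq:generic}.
\end{enumerate}
The first two hold on nonempty open subsets of $\CC^{r+1}$, the first because $a$ is regular.

The solutions of \eqref{eq:generic} form the fiber over $c$ of the map $(\xi,y)\mapsto(g_j\xi^{-u_j})_j$. In characteristic zero the critical values of this map lie in a proper closed subset of $\Omega^{r+1}$. The third condition holds outside that subset.

By Claim~\ref{cla:ann}, the points of $\{A=0\}$ that are not in $g((\Omega^*)^r)$ lie in a closed set $V$ of dimension at most $r-1$. The vectors $c$ with $c\xi^u\in V$ for some $\xi$ form a set of dimension at most $r$. The fourth condition holds outside its closure.

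A proper closed subset of $\Omega^{r+1}$ meets $\CC^{r+1}$ in a proper closed subset, as one sees by expanding its equations in a basis of $\Omega$ over $\CC$. So some $c\in(\CC^*)^{r+1}$ satisfies all four conditions.

By the first condition and Hensel's lemma, \eqref{eq:generic} has $\nu$ distinct nondegenerate solutions whose coordinates are units of $\CC[[\varepsilon]]$. All of them have $v(\xi)=0$.

Now consider $A(c\xi^u)$ as a Laurent polynomial in $\xi$. Its leading coefficient is $A_\alpha c^\alpha$, which has positive value. By the second condition the sum of its coefficients has value zero. If all its nonzero roots had nonnegative value, then every coefficient would have value at least that of the leading one, which is impossible. So it has a root $\xi\in\Omega^*$ with $v(\xi)<0$. By the last two conditions this root gives one more nondegenerate solution.
\end{proof}

Let $\hat v:K(y)^*\to\QQ\times\QQ^r$ be a valuation obtained from $v$ and $T_1,\ldots,T_r$ as in Fact~\ref{fact:val}. It satisfies $\hat v(b)=(v(b),0)$ for $b\in K^*$, and the vectors $\hat v(T_i)$ are the standard basis of $\{0\}\times\QQ^r$.

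\begin{lemma}\label{lem:span}
The vectors $\hat v(f)$, for $f\in\cG$, span a space of dimension at most $r$ over $\QQ$.
\end{lemma}

\begin{proof}
Suppose that $r+1$ members of $\cG$ have linearly independent values. They are algebraically dependent over $K$, since they lie in $K[y]$. Let $S$ be a minimal algebraically dependent subset. It has transcendence degree $|S|-1$. Add $r+1-|S|$ of the variables $y_i$ to obtain a tuple $g\in\cG^{r+1}$ of transcendence degree $r$.

Let $A$ be the annihilator of $g$, scaled as in Lemma~\ref{lem:vertex}. It divides a relation among the members of $S$, so it involves only their variables. Hence the linear map $\beta\mapsto\sum_j\beta_j\hat v(g_j)=\hat v(g^\beta)$ is injective on the support of $A$. Let $\alpha$ be its unique minimizer there. Then $\alpha$ is a vertex, because otherwise it would be a rational convex combination of points with larger value.

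By Lemma~\ref{lem:vertex}, for every other $\beta$ in the support,
\[
\hat v(A_\alpha g^\alpha)=\hat v(g^\alpha)<\hat v(g^\beta)\le\hat v(A_\beta g^\beta).
\]
This contradicts $A(g)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Each $T_i$ is a product of members of $\cG$, so the span in Lemma~\ref{lem:span} contains $\{0\}\times\QQ^r$. By the lemma it equals $\{0\}\times\QQ^r$. Let $v_1$ be the first coordinate of $\hat v$. It is a valuation that extends $v$ from $K$ to $K(y)$, and we have shown that it vanishes on $\cG$. In particular $v_1(y_i)=0$ for all $i$, and so $v_1\ge0$ on $\CC[x]$.

Suppose that $P(T_1(a,y),\ldots,T_r(a,y))=0$ for a nonzero complex polynomial $P$. Then $P(T_1,\ldots,T_r)$ lies in the ideal of $\CC[x]$ generated by the differences $x_l-a_l$ with $x_l$ in $x'$. Thus $v_1(P(T_1,\ldots,T_r))>0$. But the coefficients of $P$ are complex, so the formula in Fact~\ref{fact:val} gives $v_1(P(T_1,\ldots,T_r))=0$.
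\end{proof}

\subsection{Finding regular points}\label{sec:points}

We construct a set of points that depends only on $k,\delta,n,d,t,e$. Put
\[
B=(k+1)\binom{k+\delta}{\delta},\qquad m=(k+1)t+1,\qquad M=m+B,
\]
\[
L=M+(k+1)(t+3),\qquad E=\max(e,\delta M),\qquad Z=2^{5L^2}(64L^2E)^{5L}d^kU .
\]
Let $\cP_0$ consist of the points $(\pi_1^i,\ldots,\pi_n^i)$ with $0\le i<\binom{n+\delta B}{n}$. Let $\cW$ consist of the $n\times M$ matrices obtained by appending $B$ standard basis vectors, as columns, to a matrix of $\cW_{n,m}$. Repeated columns are allowed. For $p\in\cP_0$, $W\in\cW$ and $w\in(\CC^*)^M$ define
\[
\chi_{p,W}(w)=\Big(p_l\prod_{i=1}^Mw_i^{W_{l,i}}\Big)_{l\in[n]},
\qquad
a_{p,W}(\sigma)=\chi_{p,W}(\pi_1^\sigma,\ldots,\pi_M^\sigma).
\]
Finally, let
\[
\cP=\{a_{p,W}(\sigma)\;:\;p\in\cP_0,\ W\in\cW,\ \sigma\in\{0,1,\ldots,Z\}\}\subset\ZZ^n .
\]

\begin{proposition}\label{prop:points}
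For every test, some point of $\cP$ is regular for it.
\end{proposition}

Fix a test $(g,u)$, and write $g_j=q_j+h_j(\mu_{j,1},\ldots,\mu_{j,t})$ as in Definition~\ref{def:factor}. Let $\psi$ be the list of the following polynomials in $x'$:
\begin{itemize}
\item the coefficients of $q_0,\ldots,q_r$ as polynomials in $y$, which are at most $B$ polynomials of degree at most $\delta$;
\item the $x'$-parts of the monomials $\mu_{j,i}$, which are fewer than $m$ monomials.
\end{itemize}
The coefficients of the system \eqref{eq:system} are polynomial functions of $\psi(a)$ and $c$. View $\psi$ as a map on $\CC^n$, and let $Y$ be the closure of its image. This is an irreducible variety.

\begin{claim}\label{cla:dense}
There are $p\in\cP_0$ and $W\in\cW$ such that the points $\psi(a_{p,W}(\sigma))$, for $\sigma=0,1,2,\ldots$, are dense in $Y$.
\end{claim}

\begin{proof}
By the Jacobian criterion, the matrix $(x_l\,\partial\psi_i/\partial x_l)_{i,l}$ has rank $\dim Y$ over $\CC(x)$. Divide the row of each monomial in the second part of the list by that monomial, and call the result $\cJ(x)$. These rows now form a constant integer matrix $\Lambda$ with fewer than $m$ rows. There are at most $B$ other rows, and their entries have degree at most $\delta$. So every minor of $\cJ(x)$ has degree at most $\delta B$. By Fact~\ref{fact:primes}, some $p\in\cP_0$ satisfies $\rank\cJ(p)=\dim Y$.

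By Claim~\ref{cla:bias} there is $W'\in\cW_{n,m}$ with
\[
\rank(\cJ(p)W')\ge\rank(\Lambda W')=\rank\Lambda\ge\dim Y-B.
\]
Appending a standard basis vector to $W'$ appends a column of $\cJ(p)$ to the product. As long as the rank is less than $\dim Y$, a suitable choice increases it. Hence some $W\in\cW$ satisfies $\rank(\cJ(p)W)=\dim Y$.

Up to nonzero scalings of the rows, $\cJ(p)W$ is the Jacobian of $\psi\circ\chi_{p,W}$ at $(1,\ldots,1)$. So the image of this map is dense in $Y$. The points $(\pi_1^\sigma,\ldots,\pi_M^\sigma)$ are dense in its domain by Fact~\ref{fact:primes}, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:points}]
Take $p$ and $W$ from Claim~\ref{cla:dense}, and write $a(\sigma)=a_{p,W}(\sigma)$ and $\nu=\nu_{g,u}$. By Claim~\ref{cla:open}, the points of $Y\times(\CC^*)^{r+1}$ whose system has at least $\nu$ nondegenerate solutions form an open set. It is nonempty by the definition of $\nu$. By density there are $\sigma_0$ and $c$ with $N_{g,u}(a(\sigma_0),c)=\nu$. Fix this $c$. Then $\nu$ is the maximum of $N_{g,u}(a(\sigma),c)$ over real $\sigma$.

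We apply Theorem~\ref{thm:family} with $\zeta=(\xi,y_1,\ldots,y_r)$ and
\[
G_j=g_j(a(\sigma),y)-c_j\xi^{u_j},\qquad R_0=U,\qquad R_1=\cdots=R_r=d.
\]
Each $\mu_{j,i}(a(\sigma),y)$ is a constant times one term $\exp(\lambda\sigma)y^b$ with $\|b\|_1\le d$. We use these terms, together with
\[
\pi_1^\sigma,\ldots,\pi_M^\sigma,\qquad \xi^{\pm1},y_1^{\pm1},\ldots,y_r^{\pm1},\qquad \xi^{u_0},\ldots,\xi^{u_r}.
\]
Altogether there are at most $L$ terms, and each satisfies $\sum_i|b_i|/R_i\le1$.

Every coordinate of $a(\sigma)$ is a constant times a product of at most $M$ terms. So $q_j(a(\sigma),y)$ has degree at most $\delta M$ in the terms. The contribution of $h_j$ has degree at most $e$. Thus $G_j$ has degree at most $E$.

By Theorem~\ref{thm:family}, at most $Z$ real numbers $\sigma$ satisfy $N_{g,u}(a(\sigma),c)<\nu$. One of $a(0),\ldots,a(Z)$ is therefore regular for the test.
\end{proof}

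\subsection{The hitting set}\label{sec:hitting}

Let $\Gamma:\CC\to\CC^n$ be the polynomial curve of degree less than $|\cP|$ whose values at $0,1,\ldots,|\cP|-1$ are the points of $\cP$. By Newton's interpolation formula it maps $\ZZ$ into $\ZZ^n$. Let $\cH$ consist of all points obtained as follows. Take $\Gamma(\tau)$ with $\tau\in\{0,\ldots,d|\cP|\}$, choose at most $k$ coordinates, and overwrite them with values from $\{0,\ldots,d\}$.

\paragraph{Correctness:}
For each test, the numbers $\tau$ for which $\Gamma(\tau)$ is regular form an open subset of $\CC$. It is nonempty by Proposition~\ref{prop:points}, so its complement is finite. There are finitely many tests, and hence some $a=\Gamma(\tau_0)$ is regular for all of them. By Proposition~\ref{prop:criterion}, the polynomials $T_1(a,y),\ldots,T_r(a,y)$ are algebraically independent.

Since $F$ is algebraic over $\CC(T_1,\ldots,T_r)$, there is a nonzero complex polynomial $Q$ with $Q(T_1,\ldots,T_r,F)=0$. As $F\ne0$, we may divide $Q$ by a power of its last variable and assume that $Q(z_1,\ldots,z_r,0)\ne0$. If $F(a,y)$ were zero, then $Q(T_1(a,y),\ldots,T_r(a,y),0)=0$, contrary to independence.

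Thus $F(\Gamma(\tau),y)$ is a nonzero polynomial. Its degree is at most $d|\cP|$ in $\tau$ and at most $d$ in each $y_i$. So it is nonzero somewhere on the grid $\{0,\ldots,d|\cP|\}\times\{0,\ldots,d\}^r$, which means that $F$ is nonzero at a point of $\cH$.

\paragraph{Size and explicitness:}
We have
\[
|\cP|\le\binom{n+\delta B}{n}\cdot O\big((nm2^m)^2\big)\cdot n^B\cdot(Z+1),
\qquad
|\cH|\le(n+1)^k(d+1)^k(d|\cP|+1).
\]
For fixed $k$ and $\delta$, the number $B$ is constant, $m$, $M$ and $L$ are $O(t)$, $E=O(et)$ and $U=d^{O(1)}$. Hence $|\cH|\le2^{O(t^2)}e^{O(t)}(nd)^{O(1)}$.

The coordinates of the points of $\cP$ have $O(|\cP_0|\log n+ZM\log M)$ bits. Interpolation and evaluation take polynomial time, so $\cH$ is explicit.

For Remark~\ref{rem:k} take $\delta=0$ and $e=1$. Then $B=k+1$, $E=1$, $L=O(kt)$ and $U=(kd)^{O(k^2)}$, which gives the stated bound. This completes the proof of Theorem~\ref{thm:main}. \qed

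\section{Missing proofs from Section~\ref{sec:khov}}\label{sec:missing}

It remains to prove Theorem~\ref{thm:family}. Call a real number $\sigma$ \emph{bad} if $N(\sigma)<\nu$. By Claim~\ref{cla:open}, the bad numbers are the common real zeros of finitely many entire functions of $\sigma$. Not all of these functions vanish identically, since the maximum $\nu$ is attained. So every bad number is isolated.

Let $\Delta=\det(\zeta_i\,\partial G_j/\partial\zeta_i)_{i,j}$. A solution is nondegenerate exactly when $\Delta\ne0$. At such solutions define
\[
\Phi(\sigma,\zeta)=\sum_{i=0}^r\big(|\zeta_i|^2+|\zeta_i|^{-2}\big)+|\Delta(\sigma,\zeta)|^{-2}.
\]

Let $\sigma^*$ be bad, and let $I=(\sigma^*,\sigma^*+\eta)$ be an interval without bad numbers. By the implicit function theorem, each of the $\nu$ nondegenerate solutions at a point of $I$ continues analytically to nearby points. These continuations account for all the nondegenerate solutions there, since there are never more than $\nu$. So the nondegenerate solutions form a covering of $I$. It splits into $\nu$ disjoint real analytic \emph{branches} $\sigma\mapsto\zeta(\sigma)$.

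\begin{claim}\label{cla:escape}
Along some branch, $\Phi$ is unbounded.
\end{claim}

\begin{proof}
Otherwise all the branches stay in a compact subset of $(\CC^*)^{r+1}$, and $|\Delta|$ is bounded away from zero on them. Take a sequence tending to $\sigma^*$ along which all $\nu$ branches converge. The limits are nondegenerate solutions at $\sigma^*$. They are distinct, by the uniqueness statement of the implicit function theorem. Hence $N(\sigma^*)\ge\nu$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $\mathcal B$ be any finite set of bad numbers. For each of them choose an interval as above, with the intervals pairwise disjoint, and choose a branch as in Claim~\ref{cla:escape}. On each chosen branch $\Phi$ is a smooth function of $\sigma$ that takes all sufficiently large values. By Sard's theorem there is one number $\kappa$ that all these functions attain and that is a critical value of none of them.

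Write $\zeta_i=\exp(\rho_i+\sqrt{-1}\,\theta_i)$. Consider the following $2r+3$ equations in the $2r+3$ real unknowns $(\sigma,\rho,\theta)$:
\begin{equation}\label{eq:real}
\begin{gathered}
\operatorname{Re}G_j=\operatorname{Im}G_j=0\qquad(j=0,\ldots,r),\\
|\Delta|^2\Big(\sum_{i=0}^r\big(|\zeta_i|^2+|\zeta_i|^{-2}\big)-\kappa\Big)+1=0 .
\end{gathered}
\end{equation}
Where $\Delta\ne0$, the last left-hand side equals $|\Delta|^2(\Phi-\kappa)$. So each chosen branch contains a zero of \eqref{eq:real}, and these zeros have distinct $\sigma$-coordinates.

The Jacobian determinant of \eqref{eq:real} is nonzero at each of them. Indeed, the first $2r+2$ equations have an invertible Jacobian with respect to $(\rho,\theta)$, because $\Delta\ne0$. They locally cut out the branch. The last equation has a nonzero derivative along the branch, by the choice of $\kappa$.

We now count these zeros. The operator $\zeta_i\,\partial/\partial\zeta_i$ multiplies any product of terms by a constant. Hence $\Delta$ has degree at most $(r+1)E$ in the terms. Note that $2(r+1)\le L$. It follows that all the equations in \eqref{eq:real} have degree at most $LE+2$ in the terms and their complex conjugates. A term equals
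\[
\exp(\lambda\sigma+\ip{b,\rho})\big(\cos\ip{b,\theta}+\sqrt{-1}\sin\ip{b,\theta}\big).
\]
So the equations are real polynomials of degree at most $2(LE+2)\le4LE$ in $L$ exponentials, $L$ cosines and $L$ sines of linear forms.

We may take $\theta\in[0,2\pi)^{r+1}$. Cover this cube by $\prod_i(7R_i)$ boxes, each of the form $|\theta_i-\theta^0_i|<1/R_i$ for all $i$. In such a box the exponent $b$ of every term satisfies
\[
|\ip{b,\theta-\theta^0}|\le\sum_i|b_i|/R_i\le1<\pi/2 .
\]
Using $\theta-\theta^0$ as the unknown only multiplies each term by a complex constant. So Theorem~\ref{thm:khov} applies in each box, with $2r+3\le2L$ unknowns and $\beta=4LE$. It gives at most $2^{5L^2}(32L^2E)^{5L}$ zeros with nonzero Jacobian determinant per box. Since $7^{r+1}\le2^{5L}$, we conclude that
\[
|\mathcal B|\le2^{5L^2}(64L^2E)^{5L}\,R_0R_1\cdots R_r .
\]
As $\mathcal B$ was an arbitrary finite set of bad numbers, the theorem follows.
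\end{proof}

\begin{thebibliography}{BLMSSS26}

\bibitem[AGHP92]{AGHP92}
N.~Alon, O.~Goldreich, J.~H{\aa}stad and R.~Peralta.
Simple constructions of almost $k$-wise independent random variables.
\emph{Random Structures and Algorithms}, 3(3):289--304, 1992.

\bibitem[ASSS16]{ASSS16}
M.~Agrawal, C.~Saha, R.~Saptharishi and N.~Saxena.
Jacobian hits circuits: hitting sets, lower bounds for depth-$D$ occur-$k$ formulas and depth-3 transcendence degree-$k$ circuits.
\emph{SIAM J. Comput.}, 45(4):1533--1562, 2016.

\bibitem[AV08]{AV08}
M.~Agrawal and V.~Vinay.
Arithmetic circuits: a chasm at depth four.
In \emph{FOCS}, 2008.

\bibitem[BG84]{BG84}
R.~Bieri and J.~R.~J.~Groves.
The geometry of the set of characters induced by valuations.
\emph{J. Reine Angew. Math.}, 347:168--195, 1984.

\bibitem[BLMSSS26]{BLMSSS26}
S.~Bhardwaj, F.~Lakhani, P.~Mukhopadhyay, R.~Saptharishi, P.~Shastri and A.~K.~Sinhababu.
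Hitting sets from derivations: Waring rank and noncommutative ABPs.
arXiv:2609.34436, 2026.

\bibitem[BMS13]{BMS13}
M.~Beecken, J.~Mittmann and N.~Saxena.
Algebraic independence and blackbox identity testing.
\emph{Inf. Comput.}, 222:2--19, 2013.

\bibitem[BT88]{BT88}
M.~Ben-Or and P.~Tiwari.
A deterministic algorithm for sparse multivariate polynomial interpolation.
In \emph{STOC}, 1988.

\bibitem[DDS21]{DDS21}
P.~Dutta, P.~Dwivedi and N.~Saxena.
Deterministic identity testing paradigms for bounded top-fanin depth-4 circuits.
In \emph{CCC}, 2021. arXiv:2304.11325.

\bibitem[DS07]{DS07}
Z.~Dvir and A.~Shpilka.
Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits.
\emph{SIAM J. Comput.}, 36(5):1404--1434, 2007.

\bibitem[EP05]{EP05}
A.~J.~Engler and A.~Prestel.
\emph{Valued Fields}. Springer, 2005.

\bibitem[GKPS11]{GKPS11}
B.~Grenet, P.~Koiran, N.~Portier and Y.~Strozecki.
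The limited power of powering: polynomial identity testing and a depth-four lower bound for the permanent.
In \emph{FSTTCS}, 2011. arXiv:1107.1434.

\bibitem[GOS25]{GOS25}
A.~Garg, R.~Oliveira and A.~K.~Sengupta.
Rank bounds and PIT for $\Sigma^3\Pi\Sigma\Pi^d$ circuits via a non-linear Edelstein-Kelly theorem.
arXiv:2504.14729, 2025.

\bibitem[GOSSS26]{GOSSS26}
Garg, Oliveira, Sengupta, Shalmon and Shpilka, 2026.
Result on $\Sigma^{O(1)}\Pi\Sigma\Pi^{2}$ circuits, as described in \cite{KST26}.

\bibitem[Gup14]{Gup14}
A.~Gupta.
Algebraic geometric techniques for depth-4 PIT \& Sylvester-Gallai conjectures for varieties.
ECCC TR14-130, 2014.

\bibitem[GW25]{GW25}
Z.~Guo and S.~Wang.
Deterministic depth-4 PIT and normalization.
Preprint, 2025.

\bibitem[Kho91]{Kho91}
A.~G.~Khovanskii.
\emph{Fewnomials}. Translations of Mathematical Monographs 88, AMS, 1991.

\bibitem[Koi11]{Koi11}
P.~Koiran.
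Shallow circuits with high-powered inputs.
In \emph{Innovations in Computer Science}, 2011.

\bibitem[KPT15]{KPT15}
P.~Koiran, N.~Portier and S.~Tavenas.
A Wronskian approach to the real $\tau$-conjecture.
\emph{J. Symbolic Comput.}, 68:195--214, 2015.

\bibitem[KS09]{KS09}
N.~Kayal and S.~Saraf.
Blackbox polynomial identity testing for depth 3 circuits.
In \emph{FOCS}, 2009.

\bibitem[KST26]{KST26}
N.~Kaplan, A.~Shpilka and Y.~Tal.
PIT and reconstruction for sums of powers.
arXiv:2611.07106, 2026.

\bibitem[LST21]{LST21}
N.~Limaye, S.~Srinivasan and S.~Tavenas.
Superpolynomial lower bounds against low-depth algebraic circuits.
In \emph{FOCS}, 2021.

\bibitem[PS21]{PS21}
S.~Peleg and A.~Shpilka.
Polynomial time deterministic identity testing algorithm for $\Sigma^{[3]}\Pi\Sigma\Pi^{[2]}$ circuits via Edelstein-Kelly type theorem for quadratic polynomials.
In \emph{STOC}, 2021. arXiv:2006.08263.

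\bibitem[SS12]{SS12}
N.~Saxena and C.~Seshadhri.
Blackbox identity testing for bounded top-fanin depth-3 circuits: the field doesn't matter.
\emph{SIAM J. Comput.}, 41(5):1285--1298, 2012.

\bibitem[SV18]{SV18}
S.~Saraf and I.~Volkovich.
Black-box identity testing of depth-4 multilinear circuits.
\emph{Combinatorica}, 38(5):1205--1238, 2018.

\bibitem[Tau26]{Tau26}
A disproof of the $\tau$-conjecture for Newton polygons.
Preprint, arXiv:2612.49731.

\end{thebibliography}

\end{document}
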